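\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\Norm}{\mathfrak{N}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\Hur}{H^1_{\mathrm{ur}}}
\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
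\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dens}{dens}

\title{Densities of Selmer Ranks for Prime Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field with no rational point of order $2$. We prove that each $2$-Selmer rank has a natural density among the quadratic twists of $E$ by primes, and we give a formula for it. If the $2$-division field has Galois group $S_3$, we do the same for twists with any fixed number $k$ of prime factors, ordered by norm. The answer is then given by $k$ steps of a Markov chain built from the operator of Klagsbrun, Mazur, and Rubin. All results are unconditional. The proof identifies the one bit of information that the Chebotarev argument misses with the spin of a prime ideal in the $2$-division field.
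\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E\colon y^2=f(x)$ be an elliptic curve over a number field $F$, with $f\in\OO_F[x]$ a monic cubic. Write $\Delta$ for the discriminant of $f$, and put $K=F(E[2])$ and $G=\Gal(K/F)$. For $d\in F^\times/F^{\times2}$, let $E^d$ be the twist $y^2=d^3f(x/d)$. Its \emph{Selmer rank} is $\dim_{\FF_2}\Sel_2(E^d/F)$. We study the statistics of this rank under one of two conditions:
\begin{enumerate}
\item[(C1)] $E(F)[2]=0$, that is, $G$ is cyclic of order $3$ or isomorphic to $S_3$;
\item[(C2)] $G\cong S_3$.
\end{enumerate}

Much is known about the family of all twists. Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD}, and Kane \cite{Kane} treated curves over $\QQ$ with full rational $2$-torsion. Under (C2), Klagsbrun, Mazur, and Rubin \cite{KMR2} described the Selmer ranks by the stochastic matrix $M$, indexed by non-negative integers, whose non-zero entries are
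\[
M(r,r+1)=2^{-r},\qquad M(r,r-1)=1-2^{-r}.
\]
They count twists in a non-standard order. Their twists also carry many auxiliary primes, which lets them average over both ramified local characters at each prime that affects the rank. Natural orderings were later treated by Smith \cite{Smith} and, under the Extended Riemann Hypothesis, by Keliher and Park \cite{KP}. Twists with a bounded number of prime factors have density zero in these families.

For the twist by a single prime, there is nothing to average over. Klagsbrun et al.\ point to this finer question in the introduction of \cite{KMR2}. Chebotarev arguments handle the primes that do not split completely in $K$; see \cite{MR, BPT}. For the completely split primes, the only unconditional density theorem we know is that of Friedlander, Iwaniec, Mazur, and Rubin \cite[Theorems 1.2 and 10.1]{FIMR}. It concerns $F=\QQ$ and a cyclic cubic field $K$ whose totally positive units are squares, and it was the reason for introducing the spin of a prime ideal. Koymans and Milovic \cite{KM} proved that spins oscillate in non-cyclic Galois extensions of $\QQ$, but in degree $6$ their theorem depends on an open conjecture about short character sums.

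Our goal is to determine the distribution of Selmer ranks of prime twists for every curve satisfying (C1), over every number field. This includes the generic case (C2).

Let $\Sigma$ be a finite set of places of $F$ containing the infinite places, the places above $2$, and the places of bad reduction. A \emph{datum} on $\Sigma$ is an element $c=(c_v)$ of $\prod_{v\in\Sigma}F_v^\times/F_v^{\times2}$. Let $\ff(d)$ be the product of the primes outside $\Sigma$ at which $d$ has odd valuation. For $k\geq1$, put
\[
D_k(c)=\{d\in F^\times/F^{\times2}:\ d\in c_v\text{ for all }v\in\Sigma,\ \ff(d)\text{ has exactly $k$ prime factors}\}.
\]
Thus $D_1(c)$ is the family of prime twists with prescribed behavior at $\Sigma$. Writing $\Norm$ for the absolute norm, we define
\[
\dens_k(c,s)=\lim_{X\to\infty}\frac{\#\{d\in D_k(c):\Norm\ff(d)\leq X,\ \dim\Sel_2(E^d/F)=s\}}{\#\{d\in D_k(c):\Norm\ff(d)\leq X\}}.
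\]

Let $\Sel(c)\subset H^1(F,E[2])$ consist of the classes that are unramified outside $\Sigma$ and lie in the Kummer image of $E^{c_v}(F_v)$ for each $v\in\Sigma$. For the trivial datum, this is $\Sel_2(E/F)$. Put
\[
r(c)=\dim_{\FF_2}\Sel(c),\qquad \kappa(c)=\prod_{v\in\Sigma}(c_v,\Delta)_v\in\{\pm1\},
\]
where $(\cdot,\cdot)_v$ is the Hilbert symbol. Over $K$, the elements of $\Sel(c)$ become homomorphisms to $E[2]$. Define $m(c)$ so that together they cut out an extension of $K$ of degree $4^{m(c)}$. Under (C2), we have $m(c)=r(c)$; see Lemma~\ref{lem:indep}.

\begin{thm}\label{thm:prime}
Assume (C1). Let $c$ be a datum, and write $r=r(c)$ and $m=m(c)$. Then $\dens_1(c,s)$ exists for every $s$, and it vanishes except for the following values.
\begin{enumerate}
\item[(i)] If $\kappa(c)=-1$, then
\[
\dens_1(c,r-1)=1-\frac1{2^{r}},\qquad \dens_1(c,r+1)=\frac1{2^{r}}.
\]
\item[(ii)] If $\kappa(c)=1$, then
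\begin{gather*}
\dens_1(c,r-2)=\frac13-\frac1{2^r}+\frac{2}{3\cdot4^m},\qquad
\dens_1(c,r)=\frac23+\frac1{2^r}-\frac{5}{6\cdot4^m},\\
\dens_1(c,r+2)=\frac1{6\cdot 4^m}.
\end{gather*}
\end{enumerate}
\end{thm}

The Chebotarev Density Theorem gives (i) and the first value in (ii). The other two values in (ii) require spins. Our estimates are uniform enough to allow further primes in the twist. Put
\[
P_\pm=\tfrac13I\pm\tfrac12M+\tfrac16M^2 .
\]

\begin{thm}\label{thm:k}
Assume (C2). For every datum $c$, every $k\geq1$, and every $s\geq0$,
\[
\dens_k(c,s)=\bigl(P_+^k+\kappa(c)P_-^k\bigr)(r(c),s).
\]
In particular, the average of $\#\Sel_2(E^d/F)$ over $d\in D_k(c)$ is
\[
3+\bigl(2^{r(c)}-3\bigr)\frac{5^k+\kappa(c)}{8^k}.
\]
\end{thm}

So the Markov model of \cite{KMR2} is exact at every finite stage, for actual twists in their natural order.

\begin{table}[h]
\caption{The densities in Theorem~\ref{thm:prime}(ii) under (C2).}
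\renewcommand{\arraystretch}{1.2}
\[
\begin{array}{c|c|c|c}
r&\text{rank }r-2&\text{rank }r&\text{rank }r+2\\\hline
0&0&5/6&1/6\\
1&0&23/24&1/24\\
2&1/8&83/96&1/96\\
3&7/32&299/384&1/384
\end{array}
\]
\end{table}

The proof sorts the primes of $K$ into finitely many classes modulo local squares. We count the classes by Chebotarev conditions and then show that a spin oscillates within each class. This scheme for computing a density is also that of Chan, McMeekin, and Milovic \cite{CMM}. That Selmer groups of twists can be described by classes, spins, and symbols of primes is shown in great generality by Smith \cite{Smith}. Two points make the present case accessible. First, only one spin remains, and it belongs to an automorphism of order $3$. Second, the resulting character sums run over the integers of a subfield of index $3$, so they are long enough for Burgess's method whatever the degree of $F$.

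Condition (C1) excludes only the easy cases: if it fails, the rank of a prime twist is determined by a Frobenius class (Remark~\ref{rem:reducible}). Hence $\dens_1(c,s)$ exists for every elliptic curve. We use (C2) in Theorem~\ref{thm:k} so that $m(c)$ need not be tracked separately. Klagsbrun et al.\ expect that in general the rank is not determined by Chebotarev conditions; we do not prove this.

We close with two examples over $\QQ$, both satisfying (C2). The curve $X_0(11)$ has trivial $2$-Selmer group. Among the primes $p\equiv1\bmod 8$ that are squares modulo $11$, its twist by $p$ has Selmer rank $0$ with density $5/6$ and Selmer rank $2$ with density $1/6$. The curve $y^2+y=x^3-x$ has Selmer rank $1$. Among the primes $p\equiv1\bmod8$ that are squares modulo $37$, its twist has Selmer rank $1$ with density $23/24$ and Selmer rank $3$ with density $1/24$.

\section{A Family of Selmer Groups}\label{sec:selmer}

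In this section we do not assume (C1). We write $T$ for the set of places of $K$ above $\Sigma$, and we consider the following property.
\begin{enumerate}
\item[(H)] $\Delta$ is a $\Sigma$-unit, and the rings $\OO_{F,\Sigma}$ and $\OO_{K,T}$ are principal ideal domains.
\end{enumerate}
It holds for all sufficiently large $\Sigma$ and persists when $\Sigma$ grows. Under (H), we will prove the main theorems together with the estimate
\begin{equation}\label{eq:total}
\#\{d\in D_k(c):\Norm\ff(d)\leq X\}\sim\frac{X(\log\log X)^{k-1}}{2^{|\Sigma|}(k-1)!\,\log X}.
\end{equation}

\begin{lem}\label{lem:enlarge}
This implies Theorems~\ref{thm:prime} and~\ref{thm:k} for arbitrary $\Sigma$.
\end{lem}

\begin{proof}
Choose $\Sigma'\supset\Sigma$ satisfying (H). An ideal equals $\ff(d)$ for $O(1)$ classes $d$. So the $d\in D_k(c)$ for which $\ff(d)$ has a factor in $\Sigma'$ are negligible compared with \eqref{eq:total}. The others are partitioned among the sets $D_k(c')$, where $c'$ extends $c$ by classes of even valuation at the places $v\in\Sigma'\setminus\Sigma$. Such a place $v$ is odd and $E^{c'_v}$ has good reduction there. Hence the Kummer image is the unramified subgroup, and $\ord_v\Delta$ is even. Thus $\Sel(c')=\Sel(c)$ and $\kappa(c')=\kappa(c)$.
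\end{proof}

We assume (H) from now on. Put $\mathcal E=\OO_{F,\Sigma}^\times/\OO_{F,\Sigma}^{\times2}$, a group of order $2^{|\Sigma|}$.

\begin{lem}\label{lem:occurs}
An element $d\in D_k(c)$ is determined by $\ff(d)$. A prime $\pp\notin\Sigma$ equals $\ff(d)$ for some $d=d_\pp\in D_1(c)$ if and only if
\begin{equation}\label{eq:occurs}
\leg{u}{\pp}=\prod_{v\in\Sigma}(u,c_v)_v\qquad\text{for all }u\in\mathcal E.
\end{equation}
\end{lem}

\begin{proof}
If $u\in\mathcal E$ is a square at each $v\in\Sigma$, then $F(\sqrt u)/F$ is unramified and split at $\Sigma$, so it is trivial by (H). This gives the first claim. It also shows that $\mathcal E$ embeds in $\prod_{v\in\Sigma}F_v^\times/F_v^{\times2}$, which has order $4^{|\Sigma|}$. By Hilbert reciprocity, the image is isotropic for the product of the Hilbert symbols, so it is its own orthogonal complement. Let $\varpi$ generate $\pp\OO_{F,\Sigma}$. Then $\leg{u}{\pp}=\prod_{v\in\Sigma}(u,\varpi)_v$. So \eqref{eq:occurs} says that $\varpi c$ is orthogonal to the image of $\mathcal E$, that is, lies in this image.
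\end{proof}

Let $e_1,e_2,e_3\in K$ be the roots of $f$, and let $L=F[x]/(f)$. For $\xi\in L$, write $\xi_i$ for its image under $x\mapsto e_i$. We use the usual identification
\[
H^1(F,E[2])=\ker\bigl(N_{L/F}\colon L^\times/L^{\times2}\to F^\times/F^{\times2}\bigr),
\]
and likewise over completions. A class is unramified at $\pp\notin\Sigma$ exactly when it has even valuation at every prime of $L$ above $\pp$.

We need the following facts from \cite[\S4]{PR} and \cite[\S5]{KMR1}. Each group $H^1(F_v,E[2])$ carries a quadratic form whose bilinear form is the local Tate pairing. The Kummer image of every quadratic twist is Lagrangian for this one form. The values of these forms on a global class sum to zero.

For $\pp\notin\Sigma$, put
\[
w(\pp)=\dim E(F_\pp)[2],\qquad t(\pp)=\dim\loc_\pp\Sel(c).
\]
Thus $w(\pp)$ is $0$, $1$, or $2$ according as the Frobenius of $\pp$ in $G$ has order $3$, $2$, or $1$, and $\dim H^1(F_\pp,E[2])=2w(\pp)$. Let $b$ be one of the two classes of odd valuation in $F_\pp^\times/F_\pp^{\times2}$. Let $\Lambda(b)$ be the Kummer image of $E^b(F_\pp)$, and write $(c,b)$ for the resulting datum on $\Sigma\cup\{\pp\}$. If $e_3\in F_\pp$, then the point $(be_3,0)$ has image
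\begin{equation}\label{eq:torsion}
\bigl(b(e_3-e_1),\ b(e_3-e_2),\ (e_3-e_1)(e_3-e_2)\bigr).
\end{equation}
So every point of order $2$ has ramified image. As $\dim\Lambda(b)=w(\pp)$, these images are all the non-zero elements of $\Lambda(b)$. Hence $\Lambda(b)$ meets the unramified subgroup $\Hur$ trivially. If $w(\pp)=2$, then \eqref{eq:torsion} is the only element of $\Lambda(b)$ with valuations (odd, odd, even), and the two choices of $b$ give different subspaces.

Let $R_\pp$ be defined like $\Sel(c)$ but with no condition at $\pp$, and put $W_\pp=\loc_\pp R_\pp$. The next lemma is contained in \cite[\S7]{KMR2}. We recall the proof because we need its last assertion.

\begin{lem}\label{lem:change}
Write $w=w(\pp)$ and $t=t(\pp)$. If $(w,t)\neq(2,0)$, then
\[
r(c,b)=r(c)+w-2t.
\]
If $(w,t)=(2,0)$, then $W_\pp=\Lambda(b)$ for exactly one $b$. We have $r(c,b)=r(c)+2$ for this $b$, and $r(c,b)=r(c)$ for the other.
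\end{lem}

\begin{proof}
By Poitou--Tate duality, $W_\pp$ is its own orthogonal complement. By the sum formula, the quadratic form vanishes on it. So $W_\pp$ is Lagrangian. The map $\loc_\pp$ has the same kernel on $\Sel(c)$ and on $\Sel(c,b)$, whence
\[
r(c,b)-r(c)=\dim(W_\pp\cap\Lambda(b))-t,\qquad t=\dim(W_\pp\cap\Hur).
\]
The case $w=0$ is trivial. If $w=1$, the only Lagrangians are $\Hur$ and $\Lambda(b)$, and the claim follows. If $w=2$, there are six Lagrangians, forming two families of three. Two distinct ones meet trivially if they are in the same family, and in a line otherwise. So $\Hur$ and the two spaces $\Lambda(b)$ form one family. The space $W_\pp$ equals $\Hur$ if $t=2$, lies in the other family if $t=1$, and is one of the $\Lambda(b)$ if $t=0$.
\end{proof}

Note that $\Sel_2(E^{d_\pp}/F)=\Sel(c,b)$, where $b$ is the class of $d_\pp$ at $\pp$. The lemma leaves its rank undecided on just one set of primes.

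\begin{defn}
Let $Z(c)$ be the set of primes $\pp\notin\Sigma$ satisfying \eqref{eq:occurs} with $w(\pp)=2$ and $t(\pp)=0$. For $\pp\in Z(c)$, put $j(\pp)=1$ if $E^{d_\pp}$ has Selmer rank $r(c)+2$, and $j(\pp)=-1$ if it has Selmer rank $r(c)$.
\end{defn}

\section{Spins in the Two-Division Field}\label{sec:spin}

Assume (C1), and let $\sigma\in G$ be the element of order $3$ with $\sigma e_3=e_1$. We identify non-zero ideals of $\OO_{K,T}$ with ideals of $\OO_K$ prime to $T$. For $\alpha,\beta\in\OO_{K,T}$ with $\beta\ne0$, we write $\leg\alpha\beta$ for the quadratic residue symbol modulo $\beta\OO_{K,T}$. Let
\[
\VV_T=\prod_{v\in T}K_v^\times/K_v^{\times2},
\]
and let $[\alpha]\in\VV_T$ be the class of $\alpha\in K^\times$. For non-zero $\alpha,\beta\in\OO_{K,T}$, quadratic reciprocity reads
\begin{equation}\label{eq:QR}
\leg\alpha\beta=\langle\alpha,\beta\rangle\leg\beta\alpha,\qquad\text{where }\langle\alpha,\beta\rangle=\prod_{v\in T}(\alpha,\beta)_v .
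\end{equation}
The sign $\langle\alpha,\beta\rangle$ depends only on $[\alpha]$ and $[\beta]$. As in Lemma~\ref{lem:occurs}, a $T$-unit of trivial class is a square. So a generator of a given ideal with a given class is unique up to squares of $T$-units, and the following makes sense.

\begin{defn}\label{defn:spin}
Let $\rho\in\VV_T$, and let $\bb$ be an ideal prime to $T$. If $\aaa$ is prime to $T$ and $\aaa\OO_{K,T}$ has a generator $\alpha$ with $[\alpha]=\rho$, put
\[
\spin(\aaa;\rho,\bb)=\leg{\sigma\alpha}{\alpha}\leg{\alpha}{\bb}.
\]
For all other ideals $\aaa$ of $\OO_K$, put $\spin(\aaa;\rho,\bb)=0$.
\end{defn}

\subsection{Known Results}
For $\bb=(1)$, this is a version of the spin of \cite{FIMR}, with the class $\rho$ in place of total positivity. It is proved there that the spin oscillates over the principal primes of a cyclic cubic extension of $\QQ$ whose totally positive units are squares. The version we need is proved in Section~\ref{sec:analytic}.

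Involutions behave differently: by \cite[\S12]{FIMR}, their spins are determined by congruence conditions. Here is a short proof of this in our setting.

\begin{lem}\label{lem:involution}
Let $\iota\in G$ have order $2$, and let $\alpha\in\OO_{K,T}$ be a non-unit coprime to $\iota\alpha$. Then $\leg{\iota\alpha}{\alpha}$ depends only on $[\alpha]$.
\end{lem}

\begin{proof}
Let $K_1$ be the fixed field of $\iota$, so that $K=K_1(\sqrt\Delta)$. Write $\alpha=a+b\sqrt\Delta$ and $N=\alpha\cdot\iota\alpha=a^2-\Delta b^2$. Then $a$ and $b$ are non-zero, coprime, and integral outside $\Sigma$. We have $\iota\alpha\equiv2a\bmod\alpha$. Applying reciprocity twice in $K_1$, we get
\[
\leg{\iota\alpha}{\alpha}_K=\leg{2a}{N}_{K_1}=\leg{-\Delta}{2a}_{K_1}\prod_v(2a,N)_v=\prod_v(2a,-\Delta N)_v,
\]
where $v$ runs over the places of $K_1$ above $\Sigma$. The quadratic form $z\mapsto\tr_{K/K_1}(\alpha z^2)$ represents $2a$ and has determinant $4\Delta N$. So it diagonalizes with coefficients $2a$ and $2a\Delta N$, and its Hasse invariant at $v$ is $(2a,-\Delta N)_v$. Its isometry class at $v$ depends only on $\alpha$ modulo squares at the places above $v$.
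\end{proof}

\subsection{Selmer Ranks and Spin}
Suppose $z\in K^\times$ has even valuation at a prime $\PP\notin T$. We put $\psi_z(\PP)=\pm1$ according as $z$ is or is not a square in $K_\PP$. If $z$ has even valuation at all primes outside $T$, then it is a $T$-unit times a square, and \eqref{eq:QR} gives
\begin{equation}\label{eq:unit}
\psi_z(\PP)=\langle z,\pi\rangle\qquad\text{when }\PP\OO_{K,T}=\pi\OO_{K,T}.
\end{equation}

\begin{prop}\label{prop:bit}
There is a function $\theta\colon\VV_T\to\{0,\pm1\}$, depending on $c$, with the following property. Let $\pp\notin\Sigma$ split completely in $K$, let $\PP$ lie above $\pp$, and let $\pi$ generate $\PP\OO_{K,T}$. Then $\pp\in Z(c)$ if and only if $\theta([\pi])\neq0$, and in that case
\[
j(\pp)=\theta([\pi])\leg{\sigma\pi}{\pi}.
\]
\end{prop}

\begin{proof}
We have $K_\PP=F_\pp$. So membership of $\pp$ in $Z(c)$ is decided by the values $\psi_z(\PP)$ for $z\in\mathcal E$ and for $z=\xi_i$ with $\xi\in\Sel(c)$. By \eqref{eq:unit}, it depends only on $[\pi]$.

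Suppose that $\pp\in Z(c)$, and let $d\in F^\times$ represent $d_\pp$. Identify $L$ with $F(e_3)$, so that $\xi_3=\xi$ and $\xi_1=\sigma\xi$. By Lemma~\ref{lem:change}, we have $W_\pp=\Lambda(b)$ for some $b$. Thus there is $\xi\in R_\pp$ such that $(\xi_1,\xi_2,\xi_3)$ has valuations (odd, odd, even) at $\PP$, and any such $\xi$ localizes to \eqref{eq:torsion}. We have $j(\pp)=1$ exactly when $d\in b$, so
\[
j(\pp)=\psi_{(e_3-e_1)\sigma(d\xi)}(\PP).
\]
Outside $\Sigma$, the element $d\xi\in L$ has odd valuation only at $\PP\cap L$. Hence
\[
d=\eta_FN_{K/F}\pi,\qquad d\xi=\eta_LN_{K/L}\pi,
\]
where $\eta_F\in F^\times$ and $\eta_L\in L^\times$ have even valuations outside $\Sigma$. Using \eqref{eq:unit}, we obtain
\begin{equation}\label{eq:j}
j(\pp)=\bigl\langle(e_3-e_1)\sigma\eta_L,\ \pi\bigr\rangle\leg{\sigma N_{K/L}\pi}{\pi}.
\end{equation}

We claim that the same $\eta_L$ serves for every other triple $(\pp',\PP',\pi')$ as in the statement with $[\pi']=[\pi]$. Define $d'$ and $\xi'$ by
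\[
d'=\eta_FN_{K/F}\pi',\qquad d'\xi'=\eta_LN_{K/L}\pi'.
\]
At all places above $\Sigma$, they have the same square classes as $d$ and $\xi$. So $d'$ represents $d_{\pp'}$, and $\xi'$ satisfies the local conditions at $\Sigma$. Both $N_{L/F}\xi$ and $N_{L/F}\xi'$ equal $\eta_FN_{L/F}\eta_L$ modulo squares, so $\xi'$ has square norm. Moreover, $\xi'$ is unramified outside $\Sigma\cup\{\pp'\}$, and its valuations at $\PP'$ are (odd, odd, even). So $\xi'\in R_{\pp'}$ can play the role of $\xi$, and the claim follows.

If $G$ is cyclic, then $K=L$ and \eqref{eq:j} finishes the proof. Otherwise, let $\tau$ generate $\Gal(K/L)$. Then $\sigma N_{K/L}\pi=\sigma\pi\cdot\sigma\tau\pi$. Since $\sigma\tau$ is an involution, Lemma~\ref{lem:involution} shows that $\leg{\sigma\tau\pi}{\pi}$ depends only on $[\pi]$.
\end{proof}

\begin{rem}\label{rem:reducible}
Suppose that (C1) fails, say $e_3\in F$. Then $L=L'\times F$, where the second factor corresponds to $e_3$. The argument above applies with $N_{K/L}\pi$ replaced by $(1,N_{K/F}\pi)$, and it gives $j(\pp)=\langle(e_3-e_1)(\eta_L)_1,\pi\rangle$. So $j(\pp)$ depends only on $[\pi]$, and hence only on the class of $\PP$ in a fixed ray class group of $K$. Condition \eqref{eq:occurs} and the numbers $w(\pp)$ and $t(\pp)$ are also determined by the Frobenius of $\pp$ in a fixed finite extension. So the densities $\dens_1(c,s)$ exist by the Chebotarev Density Theorem.
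\end{rem}

\section{Counting Primes with a Given Localization}\label{sec:cheb}

In this section we assume (C1) and find the distribution of $(w(\pp),t(\pp))$. For Theorem~\ref{thm:k}, we must let $\Sigma$ vary. So fix $k$ and a set $\Sigma_0$ satisfying (H). Let $\Sigma$ be the union of $\Sigma_0$ and fewer than $k$ further primes, and let $Q$ be the product of the norms of those primes. Implied constants depend only on $E$, $\Sigma_0$, and $k$. Note that $|\Sigma|$ and $r(c)$ are $O(1)$ for every datum $c$ on $\Sigma$.

Let $\Xi$ be the subgroup of $K^\times/K^{\times2}$ generated by all $\xi_i$ with $\xi\in\Sel(c)$. By Kummer theory, $|\Xi|=4^{m(c)}$.

\begin{lem}\label{lem:indep}
\begin{enumerate}
\item[(i)] The product map $\mathcal E\times\Sel(c)\to L^\times/L^{\times2}$ is injective.
\item[(ii)] The image of $\mathcal E$ in $K^\times/K^{\times2}$ is $\mathcal E/\langle\Delta\rangle$, and it meets $\Xi$ trivially.
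\item[(iii)] Each map $\xi\mapsto\xi_i$ embeds $\Sel(c)$ in $\Xi$. Under (C2), we have $m(c)=r(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $u\xi$ is a square in $L$, then taking norms shows that $u$ is a square in $F$. This gives (i). The kernels of the maps from $F^\times/F^{\times2}$ and $L^\times/L^{\times2}$ to $K^\times/K^{\times2}$ are generated by $\Delta$. The operator $1+\sigma+\sigma^2$ fixes the image of $\mathcal E$ and kills $\Xi$. This gives (ii) and, with (i), the first part of (iii).

Now assume (C2). Every element of $\Xi$ has the form $\xi_1\zeta_2$ with $\xi,\zeta\in\Sel(c)$. If $\xi_1\zeta_2$ is a square, then so is its conjugate $\xi_1\zeta_3$. Then $\zeta_2\zeta_3$ is a square, and hence so is $\zeta_1$. Thus $\zeta$ and $\xi$ are trivial, and $|\Xi|=4^{r(c)}$.
\end{proof}

We say that $\Sigma$ is \emph{regular at $Y$} if
\begin{equation}\label{eq:regular}
\Bigl|\sum_{\Norm\qq\leq Y}\psi(\qq)\Bigr|\leq\frac{Y}{(\log Y)^2}
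\end{equation}
for every primitive Hecke character $\psi$ of order $2$ of $F$, $L$, or $K$ that is unramified outside $\Sigma$. The sum is over prime ideals of the field in question. By the prime ideal theorem for Hecke characters, $\Sigma_0$ is regular at all large $Y$.

\begin{prop}\label{prop:cheb}
Suppose that $\Sigma$ is regular at $Y$. Let $c$ be a datum on $\Sigma$, with $r=r(c)$ and $m=m(c)$, and let $\lambda$ be a character of $\mathcal E$. The number of $\pp\notin\Sigma$ with $\Norm\pp\leq Y$, $\leg{\cdot}{\pp}=\lambda$, and $(w(\pp),t(\pp))=(w,t)$ is
\[
\Bigl(2^{-|\Sigma|}p(w,t)+O\Bigl(\frac1{\log Y}\Bigr)\Bigr)\frac{Y}{\log Y}.
\]
If $\lambda(\Delta)=-1$, then $p(1,0)=2^{-r}$ and $p(1,1)=1-2^{-r}$. If $\lambda(\Delta)=1$, then
\[
p(0,0)=\tfrac23,\quad p(2,0)=\tfrac13 4^{-m},\quad p(2,1)=2^{-r}-4^{-m},\quad p(2,2)=\tfrac13-2^{-r}+\tfrac23 4^{-m}.
\]
In each case, the remaining values of $p$ are zero.
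\end{prop}

\begin{proof}
Consider a subgroup of square classes of $F$, $L$, or $K$ with even valuations outside $\Sigma$. By \eqref{eq:regular} and orthogonality, the primes of that field are equidistributed among the characters of the subgroup, with an error of the stated size. We may ignore the $O(\sqrt Y)$ primes of relative degree greater than $1$ over $F$. In particular, the primes $\pp$ with $\leg\cdot\pp=\lambda$ have proportion $2^{-|\Sigma|}$.

If $\lambda(\Delta)=-1$, these primes have $w=1$. Each lies below exactly one prime $\qq$ of $L$ of relative degree $1$. A class in $\Sel(c)$ is trivial at $\pp$ exactly when it is a square at $\qq$, because its norm is a square. Lemma~\ref{lem:indep}(i) now gives $p(1,0)=2^{-r}$.

If $\lambda(\Delta)=1$, these primes have $w=0$ or $w=2$. Those with $w=2$ lie below $|G|$ primes $\PP$ of $K$, and $\mathcal E/\langle\Delta\rangle$ has order $3\cdot2^{|\Sigma|}/|G|$. By Lemma~\ref{lem:indep}(ii), they have proportion $2^{-|\Sigma|}/3$, and the character $z\mapsto\psi_z(\PP)$ of $\Xi$ is equidistributed. We have $t=0$ when this character is trivial, which has probability $4^{-m}$. The three lines in $\Hur$ are given by the triviality of one of the three coordinates. So $\loc_\pp\Sel(c)$ lies in a given line with probability $2^{-r}$, by Lemma~\ref{lem:indep}(iii). Hence $t=1$ has probability $3(2^{-r}-4^{-m})$. The other values follow by subtraction.
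\end{proof}

Next we show that most sets $\Sigma$ are regular. Let $\psi$ be a non-principal ray class character of a fixed number field, with finite modulus $\mathfrak m$. Mellin inversion and the convexity bound for $L(s,\psi)$ (see \cite[Chapter~5]{IK}) give
\begin{equation}\label{eq:convex}
\sum_{\aaa}\psi(\aaa)e^{-\Norm\aaa/Y}\ll_\epsilon Y^{1/2}(\Norm\mathfrak m)^{1/4+\epsilon}.
\end{equation}

\begin{lem}\label{lem:bad}
There is a constant $Y_0$ such that for each $X\geq Y_0$ there is a set $\mathcal B$ of $O((\log X)^8)$ primes of $F$ with the following property. If $\Sigma\setminus\Sigma_0$ is disjoint from $\mathcal B$, then $\Sigma$ is regular at every $Y$ with $\max(Y_0,Q^{25})\leq Y\leq X$.
\end{lem}

\begin{proof}
Fix one of the three fields and a large $Y$. Let $\psi_1,\dots,\psi_R$ be the primitive characters of order $2$, with conductor of norm at most $Y^{1/4}$, for which the left side of \eqref{eq:regular} exceeds half the right side. For suitable signs, the Cauchy--Schwarz inequality and \eqref{eq:convex} give
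\[
\frac{R^2Y^2}{(\log Y)^4}\ll\frac Y{\log Y}\sum_\aaa\Bigl|\sum_{i}\pm\psi_i(\aaa)\Bigr|^2e^{-\Norm\aaa/Y}\ll\frac Y{\log Y}\bigl(RY+R^2Y^{2/3}\bigr).
\]
So $R\ll(\log Y)^3$, and the conductors of the $\psi_i$ involve $O((\log Y)^4)$ primes of $F$. Let $\mathcal B$ collect these primes for all three fields and all terms $Y_a\leq2X$ of the sequence $Y_{a+1}=Y_a(1+(\log Y_a)^{-3})$. There are $O((\log X)^4)$ such terms.

Now let $\Sigma$ and $Y$ be as in the statement, and let $\psi$ be unramified outside $\Sigma$. If it is unramified outside $\Sigma_0$, then \eqref{eq:regular} holds once $Y_0$ is large. Otherwise, its conductor involves a prime outside $\mathcal B$, and has norm $O(Q^6)$, which is at most $Y^{1/4}$. So $\psi$ is not among the $\psi_i$ for the least $Y_a\geq Y$. Passing from $Y_a$ to $Y$ changes the sum by $O(Y/(\log Y)^3)$, and \eqref{eq:regular} follows.
\end{proof}

\section{Spins of Order Three}\label{sec:analytic}

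In this section $K$, $\sigma$, and $T$ are fixed, and $n=[K:\QQ]$. Implied constants depend only on these and on $\epsilon>0$.

\begin{thm}\label{thm:spin}
Let $\delta=1/(3300n)$. For all $\rho\in\VV_T$, all $\bb$ prime to $T$, and all $X\geq2$,
\[
\sum_{\Norm\PP\leq X}\spin(\PP;\rho,\bb)\ll\Norm\bb\cdot X^{1-\delta}.
\]
\end{thm}

We use Vinogradov's method in the form of \cite[Proposition~5.2]{FIMR}. Let $(a_\aaa)$ be a sequence indexed by ideals, with $|a_\aaa|\leq1$, and let $0<\vartheta_1,\vartheta_2<1$. Suppose that for all $\epsilon>0$,
\[
\sum_{\substack{\Norm\aaa\leq x\\ \dd\mid\aaa}}a_\aaa\ll x^{1-\vartheta_1+\epsilon},\qquad
\sum_{\Norm\aaa\leq A}\sum_{\Norm\ee\leq B}v_\aaa w_\ee a_{\aaa\ee}\ll\frac{(AB)^{1+\epsilon}}{\min(A,B)^{\vartheta_2}},
\]
uniformly in $\dd$ and in $|v_\aaa|,|w_\ee|\leq1$. Then
\[
\sum_{\Norm\PP\leq X}a_\PP\ll X^{1-\vartheta_1\vartheta_2/(2+\vartheta_2)+\epsilon}.
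\]
The last constant depends on the sequence only through the constants in the hypotheses.

Write $s(\aaa)=\spin(\aaa;\rho,\bb)$. We take $a_\aaa=s(\aaa)/\Norm\bb$, $\vartheta_1=1/(192n)$, and $\vartheta_2=1/8$, so that the saving is $1/(3264n)$. Theorem~\ref{thm:spin} therefore follows from the next two propositions.

\begin{prop}\label{prop:I}
For every ideal $\dd$ and every $x\geq2$,
\[
\sum_{\Norm\aaa\leq x,\ \dd\mid\aaa}s(\aaa)\ll\Norm\bb\cdot x^{1-\frac1{192n}+\epsilon}.
\]
\end{prop}

\begin{prop}\label{prop:II}
For all $A\geq B\geq1$ and all complex numbers $v_\aaa,w_\ee$ of modulus at most $1$,
\[
\sum_{\Norm\aaa\leq A}\sum_{\Norm\ee\leq B}v_\aaa w_\ee s(\aaa\ee)\ll A^{1+\epsilon}B^{7/8}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:I}}
The first two steps adapt \cite[\S6]{FIMR}. In the third, we apply Burgess's method \cite{Burgess} with shifts taken from the fixed field $K_0$ of $\sigma$.

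Put $n_0=n/3$ and $Y=x^{1/n}$. Write $\|\alpha\|$ for the largest absolute value of a conjugate of $\alpha$. The sum is trivially $O(x/\Norm\dd)$. So we may assume that $x$ is large, that $\dd$ is prime to $T$, and that $\Norm\dd,\Norm\bb\leq Y^{1/192}$.

\medskip\noindent\emph{Step 1: from ideals to elements.}
The divisors of squares of $T$-units have finite index in the group of fractional ideals supported on $T$. Choose integral coset representatives $\cc$. If $\aaa$ has a generator of class $\rho$, then for exactly one $\cc$ we have $\aaa\cc=\alpha\OO_K$ with $[\alpha]=\rho$, and this $\alpha$ is unique up to $\OO_K^{\times2}$.

For fixed $\cc$, the valuations and square classes of $\alpha$ at the finite places of $T$ are prescribed by congruences modulo a fixed integer $D_0$. We take $D_0$ divisible by all rational primes below $T$, and put
\[
D=D_0\Norm(\dd\bb)\ll Y^{1/96}.
\]
The condition $\dd\mid\aaa$ and the value of $\leg\alpha\bb$ depend only on $\alpha$ modulo $D$. We choose $\alpha$ in the standard conical fundamental domain for a torsion-free subgroup of finite index in $\OO_K^{\times2}$; see \cite[Chapter~VI, \S3]{Lang}. It then suffices to show that
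\begin{equation}\label{eq:goalI}
\sum_{\alpha\in\mathcal A\cap\mathcal R}\leg{\sigma\alpha}{\alpha}\ll Y^{n-1/192+\epsilon}.
\end{equation}
Here $\mathcal A\subset\OO_K$ is a union of classes modulo $D$. The set $\mathcal R\subset K\otimes\RR$ is the dilate by $Y$ of one of finitely many bounded sets with Lipschitz parametrizable boundary. We include the sign conditions in $\mathcal R$, so $[\alpha]=\rho$ on $\mathcal A\cap\mathcal R$.

Put $\gamma=\sigma\alpha-\alpha$. For $\alpha\in\OO_K$ with $\gamma\neq0$, define
\[
g(\alpha)=\mathbf 1_{\mathcal A}(\alpha)\,\langle\gamma,\rho\rangle\leg\alpha\gamma .
\]
By \eqref{eq:QR}, we have $\leg{\sigma\alpha}\alpha=\leg\gamma\alpha=g(\alpha)$ when $\alpha\in\mathcal A\cap\mathcal R$ and $\gamma\neq0$.

\medskip\noindent\emph{Step 2: discarding some moduli.}
The element $\gamma$ lies in the lattice $\Gamma=(\sigma-1)\OO_K$ of rank $2n_0$, and $\|\gamma\|\ll Y$. The elements $\alpha$ with a given $\gamma$ form a coset $\ell_\gamma$ of $\OO_{K_0}$, which has $O(Y^{n_0})$ points in $\mathcal R$. Call $\gamma$ \emph{good} if $|N_{K/\QQ}\gamma|\geq x^{5/6}$ and the squarefull part $z$ of $|N_{K/\QQ}\gamma|$ is at most $Y^{1/32}$.

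If the first condition fails, then some conjugate of $\gamma$ is smaller than $Y^{5/6}$. Fixing all but one of the coordinates of $\gamma$ in a basis of $\Gamma$, we find $O(Y^{2n_0-1/6})$ such $\gamma$.

Suppose next that $\gamma\ne0$ and $Z<z\leq2Z$, where necessarily $Z\ll Y^n$. Then $\gamma$ lies in an ideal of norm $z$, and there are $O(Z^{1/2+\epsilon})$ ideals with squarefull norm in this range. Distinct elements of such an ideal are at distance at least $Z^{1/n}$. So it contains
\[
O\bigl((Y/Z^{1/n})^{2n_0}\bigr)=O(Y^{2n_0}Z^{-2/3})
\]
of our $\gamma$. Summing over dyadic $Z\geq Y^{1/32}$, we see that $O(Y^{2n_0-1/192+\epsilon})$ elements $\gamma$ are not good. Their contribution to \eqref{eq:goalI} is acceptable.

\medskip\noindent\emph{Step 3: the sum over one coset.}
Fix a good $\gamma$. Let $q$ be the product of the rational primes that divide $N_{K/\QQ}\gamma$ but not $Dz$. Then $\gamma\OO_K=\qq\zz$, where $\Norm\qq=q$ and $\Norm\zz$ divides $Dz$. The integer $q$ is odd and squarefree, and $x^{3/4}\leq q\ll x$ because $Dz\ll Y^{1/24}$. We have $\OO_K/\qq\cong\ZZ/q\ZZ$, and this identifies $\leg\cdot\qq$ with the Jacobi symbol modulo $q$.

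Put $U=Y^{3/4}$ and $V=\lfloor Y^{1/8}\rfloor$. Consider the principal prime ideals of $\OO_{K_0}$ whose norms lie in $(U^{n_0},2U^{n_0}]$ and are prime to $q$. Let $\mathcal U$ contain one generator $u$ of each, chosen with $\|u\|\ll U$. Then
\[
x^{1/4}/\log x\ll|\mathcal U|\ll U^{n_0}=x^{1/4}.
\]
For $u\in\mathcal U$ and an integer $1\leq v\leq V$, the shift $Dzuv$ preserves $\ell_\gamma$ and has size $O(Y^{11/12})$. Therefore
\begin{equation}\label{eq:shift}
\sum_{\alpha\in\ell_\gamma\cap\mathcal R}g(\alpha)=\frac1{|\mathcal U|V}\sum_{\alpha\in\ell_\gamma\cap\mathcal R}\sum_{u\in\mathcal U}\sum_{v=1}^Vg(\alpha+Dzuv)+O(\partial_\gamma),
\end{equation}
where $\partial_\gamma$ counts the points of $\ell_\gamma$ within $O(Y^{11/12})$ of the boundary of $\mathcal R$. The cosets are disjoint, so $\sum_\gamma\partial_\gamma\ll Y^{n-1/12}$.

The shift changes neither membership in $\mathcal A$ nor the residue modulo $\zz$, and $Dzu$ is prime to $\qq$. So the triple sum in \eqref{eq:shift} has absolute value at most
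\[
\sum_{a\bmod q}\nu(a)|S(a)|,\qquad S(a)=\sum_{v=1}^V\leg{a+v}q,
\]
where $\nu(a)$ counts the pairs $(\alpha,u)$ with $\alpha\equiv Dzua\bmod\qq$. Clearly $\sum_a\nu(a)\ll Y^{n_0}|\mathcal U|$. We claim that also
\begin{equation}\label{eq:energy}
\sum_a\nu(a)^2\ll Y^{n_0}|\mathcal U|.
\end{equation}

The left side counts the solutions of $\alpha u'\equiv\alpha'u\bmod\qq$. Fix $\alpha_0\in\ell_\gamma\cap\mathcal R$, and write $\alpha=\alpha_0+y$ and $\alpha'=\alpha_0+y'$, with $y,y'\in\OO_{K_0}$ of size $O(Y)$. For given $u$ and $u'$, the congruence determines $yu'-y'u$ modulo $\qq\cap\OO_{K_0}$, which is an ideal of norm $q\geq x^{3/4}$. The difference of two possible values has norm $O((YU)^{n_0})=O(x^{7/12})$. Hence $yu'-y'u$ is itself determined, and so $y$ determines $y'$. If $u=u'$, there are $O(Y^{n_0})$ choices of $y$. If $u\neq u'$, then $y$ is determined modulo $u$, which leaves $O((Y/U)^{n_0})$ choices. This proves \eqref{eq:energy}.

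Since $q$ is squarefree, Weil's bound gives Burgess's moment estimate
\[
\sum_{a\bmod q}|S(a)|^{2l}\ll_{l,\epsilon}q^{\epsilon}\bigl(qV^l+q^{1/2}V^{2l}\bigr)
\]
for every $l\geq1$; see \cite{Burgess} or \cite[\S12.4]{IK}. For $l=4n$, we have $V^l\gg x^{1/2}$, so the right side is $O(x^{1/2+\epsilon}V^{2l})$. By H\"older's inequality, the first term on the right of \eqref{eq:shift} has absolute value at most
\begin{align*}
\frac1{|\mathcal U|V}\Bigl(\sum\nu\Bigr)^{1-\frac1l}\Bigl(\sum\nu^2\Bigr)^{\frac1{2l}}\Bigl(\sum|S|^{2l}\Bigr)^{\frac1{2l}}
&\ll Y^{n_0}\Bigl(\frac{x^{1/2+\epsilon}}{Y^{n_0}|\mathcal U|}\Bigr)^{\frac1{8n}}\\
&\ll Y^{n_0-1/96+\epsilon}.
\end{align*}
Summing over the $O(Y^{2n_0})$ good $\gamma$ proves \eqref{eq:goalI}. \qed

\subsection{Proof of Proposition~\ref{prop:II}}
As in \cite[\S7]{FIMR}, we use the twisted multiplicativity of the spin. We may restrict to $\aaa$ and $\ee$ prime to $T$. Choose generators $\alpha$ and $\beta$ of these ideals in $\OO_{K,T}$, and split the sum according to $[\alpha]$ and $[\beta]$. A part vanishes unless $[u\alpha\beta]=\rho$ for some $T$-unit $u$, and then we absorb $u$ into $\alpha$. By \eqref{eq:QR},
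\[
\leg{\sigma\alpha}{\beta}=\leg{\alpha}{\sigma^2\beta}=\pm\leg{\sigma^2\beta}{\alpha},
\]
with a sign that is constant on the part. Hence
\[
s(\aaa\ee)=\pm\leg{\sigma\alpha}\alpha\leg\alpha\bb\leg{\sigma\beta}\beta\leg\beta\bb\chi_\ee(\aaa),\qquad\chi_\ee(\aaa)=\leg{\sigma\beta\cdot\sigma^2\beta}{\aaa}.
\]
After changing the coefficients, we must bound $\mathcal S=\sum_\aaa\sum_\ee v_\aaa w_\ee\chi_\ee(\aaa)$.

The product $\chi_\ee\chi_{\ee'}$ is a ray class character to a modulus of norm $O(B^4)$. It can be principal only if $\sigma(\ee\ee')\sigma^2(\ee\ee')$ is the square of an ideal. In that case, the squarefree part $\mathfrak g$ of $\ee\ee'$ is fixed by $\sigma$. Such a $\mathfrak g$ is the extension of an ideal of $K_0$ times a product of primes ramified in $K/K_0$, so $\sum_{\mathfrak g}(\Norm\mathfrak g)^{-1/2}$ converges. There are thus $O(B)$ such products $\ee\ee'$, and $O(B^{1+\epsilon})$ such pairs.

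By H\"older's inequality and the complete multiplicativity of $\chi_\ee$,
\[
|\mathcal S|^4\ll B^3\sum_\ee\Bigl|\sum_\aaa v_\aaa\chi_\ee(\aaa)\Bigr|^4=B^3\sum_{\Norm\cc\leq A^4}v'_\cc\sum_\ee w'_\ee\chi_\ee(\cc),
\]
with $v'_\cc\ll A^\epsilon$ and $|w'_\ee|=1$. The Cauchy--Schwarz inequality and \eqref{eq:convex} now give
\begin{align*}
|\mathcal S|^8&\ll B^6A^{4+\epsilon}\sum_{\ee,\ee'}\Bigl|\sum_\cc\chi_\ee\chi_{\ee'}(\cc)e^{-\Norm\cc/A^4}\Bigr|\\
&\ll B^6A^{4+\epsilon}\bigl(BA^4+B^3A^2\bigr)\ll A^{8+\epsilon}B^7 .
\end{align*}
This proves Proposition~\ref{prop:II}, and with it Theorem~\ref{thm:spin}. \qed

\section{Proof of Main Results}

We return to the notation $\Sigma_0$, $\Sigma$, $Q$ of Section~\ref{sec:cheb}, and we let $\delta$ be as in Theorem~\ref{thm:spin}. For a datum $c$ on $\Sigma$, let $a(c,s)$ be the value that Theorem~\ref{thm:prime} asserts for $\dens_1(c,s)$.

\begin{prop}\label{prop:uniform}
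Assume (C1). Suppose that $\Sigma$ is regular at $Y$ and that $Q\leq Y^{\delta/12}$. Then the number of $d\in D_1(c)$ with $\Norm\ff(d)\leq Y$ and Selmer rank $s$ is
\[
\Bigl(2^{-|\Sigma|}a(c,s)+O\Bigl(\frac1{\log Y}\Bigr)\Bigr)\frac Y{\log Y}.
\]
\end{prop}

\begin{proof}
Let $T_0$ and $T$ be the sets of places of $K$ above $\Sigma_0$ and $\Sigma$. Choose representatives $\rho$ for $\VV_{T_0}$ modulo the image of the $T_0$-units. Each prime $\PP\notin T$ has a generator $\pi$ in $\OO_{K,T_0}$ of class $\rho$ for exactly one of these $\rho$. This $\pi$ also generates $\PP\OO_{K,T}$. Its class in $\VV_T$ is determined by $\rho$ and by its residue symbols at the primes of $T\setminus T_0$. Expanding the function $\theta$ of Proposition~\ref{prop:bit} in these symbols gives
\[
\theta([\pi])=\sum_\bb\theta_{\rho,\bb}\leg\pi\bb,\qquad|\theta_{\rho,\bb}|\leq1.
\]
Here $\bb$ runs over the $O(1)$ squarefree products of primes in $T\setminus T_0$, so $\Norm\bb\leq Q^6$. We apply Proposition~\ref{prop:bit}, and then Theorem~\ref{thm:spin} with the fixed set $T_0$:
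\[
|G|\sum_{\substack{\pp\in Z(c)\\ \Norm\pp\leq Y}}j(\pp)=\sum_{\rho,\bb}\theta_{\rho,\bb}\sum_{\Norm\PP\leq Y}\spin(\PP;\rho,\bb)+O(\sqrt Y)\ll Q^6Y^{1-\delta}\leq Y^{1-\delta/2}.
\]
So $Z(c)$ is divided evenly between the ranks $r(c)$ and $r(c)+2$.

Now apply Proposition~\ref{prop:cheb} to the character $\lambda$ on the right of \eqref{eq:occurs}, for which $\lambda(\Delta)=\kappa(c)$, and use Lemma~\ref{lem:change}. Write $r=r(c)$. If $\kappa(c)=-1$, the ranks $r-1$ and $r+1$ have proportions $p(1,1)$ and $p(1,0)$. If $\kappa(c)=1$, the ranks $r-2$, $r$, and $r+2$ have proportions
\[
p(2,2),\qquad p(0,0)+p(2,1)+\tfrac12p(2,0),\qquad\tfrac12p(2,0).
\]
These are the numbers $a(c,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Take $\Sigma=\Sigma_0$ in Proposition~\ref{prop:uniform}. This gives the theorem under (H), and summing over $s$ gives \eqref{eq:total} for $k=1$. Lemma~\ref{lem:enlarge} removes (H).
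\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
We have $M^2(r,r+2)=\frac12 4^{-r}$ and $M^2(r,r-2)=1-3\cdot2^{-r}+2\cdot4^{-r}$. Since $m(c)=r(c)$, it follows that
\begin{equation}\label{eq:last}
a(c,s)=(P_++\kappa(c)P_-)(r(c),s).
\end{equation}
This settles $k=1$.

For $k\geq2$, we add the $k-1$ smaller primes one at a time with both local classes allowed, as in \cite{KMR2}. The largest prime is then handled by Proposition~\ref{prop:uniform}. Put $(p_0,p_1,p_2)=(\frac13,\frac12,\frac16)$. Let $c'$ be a datum on a set $\Sigma$ that is regular at $Y$. Sum Proposition~\ref{prop:cheb} over all $\lambda$, half of which have $\lambda(\Delta)=-1$, and apply Lemma~\ref{lem:change}. The number of pairs $(\pp,b)$ with $\Norm\pp\leq Y$, $w(\pp)=w$, and $r(c',b)=s$ is then
\begin{equation}\label{eq:step}
\Bigl(2p_wM^w(r(c'),s)+O\Bigl(\frac1{\log Y}\Bigr)\Bigr)\frac Y{\log Y}.
\end{equation}
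For these pairs, $\kappa(c',b)=(-1)^w\kappa(c')$.

Let $c$ be a datum on $\Sigma_0$, let $X$ be large, and put $\mathcal L=\log\log X$. Call a tuple of integers $(h_1,\dots,h_{k-1})$ \emph{spaced} if
\[
h_1\geq\mathcal L^2,\qquad h_{i+1}\geq\mathcal Lh_i\quad(1\leq i\leq k-2),\qquad\log X\geq\mathcal Lh_{k-1}.
\]
In the variables $\log h_i$, these conditions describe a simplex of side $\mathcal L-O(\log\mathcal L)$. Hence
\begin{equation}\label{eq:simplex}
\sum_{\text{spaced}}\frac1{h_1\cdots h_{k-1}}\sim\frac{\mathcal L^{k-1}}{(k-1)!}.
\end{equation}
Let $\mathcal B$ be as in Lemma~\ref{lem:bad}. A \emph{chain} is a tuple $(\pp_1,\dots,\pp_{k-1})$ of primes outside $\mathcal B$ such that $e^{h_i}<\Norm\pp_i\leq e^{h_i+1}$ for some spaced tuple. A chain, with a class $b_i$ of odd valuation at each $\pp_i$, extends $c$ to a datum $c^*$. Give $c^*$ the weight $\prod_i(2\Norm\pp_i)^{-1}$.

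Fix a spaced tuple and the first $i-1$ pairs $(\pp_1,b_1),\dots,(\pp_{i-1},b_{i-1})$, and let $c'$ be the datum they define. By Lemma~\ref{lem:bad}, the estimate \eqref{eq:step} holds for all $Y\in[e^{h_i},e^{h_i+1}]$. By partial summation, the sum of $(2\Norm\pp_i)^{-1}$ over the pairs $(\pp_i,b_i)$ with $w(\pp_i)=w$ and $r(c',b_i)=s$ is
\[
\frac{p_wM^w(r(c'),s)}{h_i}+O\Bigl(\frac1{h_i^2}\Bigr).
\]
The error term absorbs the omission of $\mathcal B$, which costs $O(e^{8\mathcal L-h_i})$. We iterate this over $i$ and use \eqref{eq:simplex}. The total weight of the data $c^*$ with $r(c^*)=s$ is
\begin{equation}\label{eq:plus}
\bigl(P_+^{k-1}(r(c),s)+o(1)\bigr)\frac{\mathcal L^{k-1}}{(k-1)!}.
\end{equation}
If each weight is multiplied by $\kappa(c^*)$, the total becomes
\begin{equation}\label{eq:minus}
\bigl(\kappa(c)P_-^{k-1}(r(c),s)+o(1)\bigr)\frac{\mathcal L^{k-1}}{(k-1)!}.
\end{equation}

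Call an ideal of norm at most $X$ \emph{typical} if it is the product of a chain and a prime $\pp_k$ with $\Norm\pp_k>\Norm\pp_{k-1}$. For a chain, $Q=\prod_{i<k}\Norm\pp_i$ is $X^{o(1)}$ uniformly, so the last inequality excludes only $X^{o(1)}$ primes. Apart from these exclusions, the $d\in D_k(c)$ with $\ff(d)$ typical are the elements of the sets $D_1(c^*)$ whose last prime has norm at most $X/Q$. We apply Proposition~\ref{prop:uniform} with $Y=X/Q$, which Lemma~\ref{lem:bad} permits. For each $c^*$, the number of such $d$ with Selmer rank $s$ is
\[
\bigl(a(c^*,s)+o(1)\bigr)\frac{1}{2^{k-1}Q}\cdot\frac{X}{2^{|\Sigma_0|}\log X}.
\]
Summing over $c^*$ by means of \eqref{eq:last}, \eqref{eq:plus}, and \eqref{eq:minus} gives
\begin{equation}\label{eq:final}
\Bigl(\bigl(P_+^k+\kappa(c)P_-^k\bigr)(r(c),s)+o(1)\Bigr)\frac{X\mathcal L^{k-1}}{2^{|\Sigma_0|}(k-1)!\,\log X}.
\end{equation}

By the prime ideal theorem and \eqref{eq:plus} summed over $s$, the number of typical ideals is asymptotic to $X\mathcal L^{k-1}/((k-1)!\log X)$. By Landau's theorem, the same asymptotic holds for all products of $k$ distinct prime ideals with norm at most $X$. Since $\ff(d)$ determines $d$, the $d$ with $\ff(d)$ not typical are absorbed by the error term in \eqref{eq:final}. The rows of $P_+$ sum to $1$ and those of $P_-$ sum to $0$. So \eqref{eq:final} gives both \eqref{eq:total} and the density formula, and Lemma~\ref{lem:enlarge} removes (H).

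Finally, the column vector $(2^s-3)_{s\geq0}$ is an eigenvector of $M$ with eigenvalue $1/2$. Its eigenvalues for $P_+$ and $P_-$ are therefore $5/8$ and $1/8$. The Selmer ranks in $D_k(c)$ are at most $r(c)+2k$, so the formula for the average follows.
\end{proof}

\end{document}
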